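\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\R{{\mathbb R}}
\newcommand\F{{\mathbb F}}
\newcommand\E{\operatorname{\mathbb E}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\supp{\operatorname{supp}}
\newcommand\one{{\mathbf 1}}
\renewcommand\epsilon{\varepsilon}

\begin{document}
\title[Explicit embeddings from expander codes]
{Explicit embeddings of $\ell_p^n$ into $\ell_1^{Cn}$\\ from expander codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<p<2$, a random construction of Johnson and Schechtman embeds
$\ell_p^n$ into $\ell_1^m$, $m=O(n)$, with distortion $1+\epsilon$. We
construct such an embedding in deterministic polynomial time. It is a sum of
real-valued codes on bipartite graphs, and it works with $\ell_1$ replaced by
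$\ell_r$ whenever $0<r<p<2$.

The same construction gives, for every $\eta>0$, explicit embeddings into
dimension $(1+\eta)n$ whose distortion does not depend on $n$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context}
A linear map $A:\R^n\to\R^m$ embeds $\ell_p^n$ into $\ell_r^m$ with
{\em distortion} $K$ if, after rescaling,
$\|x\|_p\le\|Ax\|_r\le K\|x\|_p$ for all $x$. In 1982 W.~B.~Johnson and
G.~Schechtman \cite{js82} proved that for $1<p<2$ the space $\ell_p^n$ embeds
into $\ell_1^m$ with distortion $1+\epsilon$ and $m\le C(p,\epsilon)n$.
G.~Pisier \cite{pis83} gave another proof, based on a series representation
of stable random variables, and the theorem is now known for all targets
$\ell_r$ with $0<r<p<2$; see \cite{blm89,js01}. If only bounded distortion is
required, then $m=(1+\eta)n$ suffices for any $\eta>0$. This was shown in
\cite{js03}, following \cite{nz01}; see also \cite{fg11,fg13}.

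All these proofs choose the embedding at random. The problem of replacing
random choice by an {\em explicit} construction in results of this kind is
discussed in \cite[Sect.~2.2]{js01} and \cite[Sect.~4]{sza06}. We call a
matrix explicit if a deterministic algorithm computes it in polynomial time.

Most of the work on this problem concerns $p=2$. P.~Indyk \cite{ind07} used
extractors and mutually unbiased bases to embed $\ell_2^n$ into $\ell_1$ with
distortion $1+o(1)$ and dimension $n2^{O((\log\log n)^2)}$. V.~Guruswami,
J.~Lee and A.~Razborov \cite{glr10} used a real version of Tanner's codes
\cite{tan81} to reach dimension $(1+\eta)n$ with distortion
$(\log n)^{O(\log\log\log n)}$. Linear dimension and bounded distortion can be
had together with $n^\gamma$ random bits, for any $\gamma>0$
\cite{glw08,is10}.

For $p<2$, Z.~Karnin \cite{kar11} constructed subspaces of proportional
dimension on which the normalized $\ell_p$ and $\ell_1$ norms are equivalent;
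see also \cite{gmm22}. This is a different property, since such a subspace
need not be isomorphic to $\ell_p^n$ with a bounded constant. For the space
$\ell_p^n$ itself, the derandomized constructions known to us are far from
linear size. Sums of stable variables can be simulated on sample spaces of
size $n^{O(\log n)}$ \cite{ind06} or $n^{\text{poly}(1/\epsilon)}$
\cite{knw10}, and averaging over a small family of maps gives bounded
distortion in dimension $O(n^3)$ \cite{lpp17}. We know of no earlier explicit
embedding of $\ell_p^n$ into $\ell_1^{O(n)}$ with bounded distortion for any
$p\in(1,2)$.

\subsection{Bounding the dimension of explicit embeddings}
In this paper the problem is solved for all $0<r<p<2$. We construct an
explicit $m\times n$ matrix $A$ such that
$$
 (1-\epsilon)\|x\|_p\le\|Ax\|_r\le(1+\epsilon)\|x\|_p\quad(x\in\R^n),
 \qquad m\le 2^{C\log^2(2/\epsilon)}\,n,
$$
where $C$ depends only on $p$ and $r$ (Theorem \ref{th:js}). We also construct
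an embedding with $m\le(1+\eta)n$ and distortion $(2/\eta)^C$
(Theorem \ref{th:tight}). The method does not reach the endpoint $p=2$.

Our approach resembles an idea that A.~Barg and G.~Z\'emor \cite{bz06} used to
improve the product bound for expander codes. They let every edge of the graph
carry a multi-bit symbol, and they describe a local code by its
{\em constrained distance}, which takes into account how heavy the nonzero
symbols are. A word with a few heavy symbols is then treated differently from
a word with many light ones, and expansion relates what a typical vertex sees
to the word as a whole. The resulting bound is better than the one obtained
from the worst-case parameters of the local codes.

We work with real symbols. The local code is estimated separately
on a few large symbols and on many small ones. As a result a vertex of degree
$\Delta$ needs to output only $O(\Delta^{1-\omega})$ numbers, for some
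$\omega>0$, whereas an estimate by the operator norm would require order
$\Delta$. Expansion shows that the large symbols are spread evenly over the
vertices. We need one graph for each range of magnitudes, and the number of
graphs grows with $n$. The saving of $\Delta^\omega$ allows all of them to
share $O(n)$ coordinates and still behave almost independently.

Section \ref{sect:prelim} describes the graphs and the local codes. Section
\ref{sect:random} recalls the random construction and isolates what has to be
imitated. The explicit construction is given and analyzed in Section
\ref{sect:explicit}, and compared with other families in Section
\ref{sect:complexity}.

\section{Preliminaries}\label{sect:prelim}
\subsection{Notation}
The exponents $0<r<p<2$ are fixed throughout. In statements about running time
we take them to be rational; nothing else depends on this. Put
$$
 q=\frac{p+2}2,\qquad \omega=\frac{2-q}{2+q},\qquad
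 \theta=\frac\omega{104},\qquad d=\lceil1/\theta\rceil .
$$
Thus $\max(1,p)<q<2$ and $0<\omega<1/3$. The letters $C,c,C_1,C_2$ denote
positive constants that depend only on $p$ and $r$; the values of $C$ and $c$
may change from line to line. Logarithms are to the base 2, and finite sets
carry the uniform distribution. An $m\times N$ matrix $Y$ is viewed as a
random linear form: $Y(x)$ is a uniformly chosen coordinate of the vector
$Yx$. In particular $\|Yx\|_r^r=m\E|Y(x)|^r$. We shall use the inequality
\begin{equation}\label{eq:cos}
 0\le1-\cos y\le\min(2,y^2/2)\le|y|^q .
\end{equation}

\subsection{Expanders and extractors}
We need two known constructions.

\begin{lemma}\cite{gg81}, \cite[Theorem 8.2]{hlw06}\label{lem:gg}
For every even $n\ge2$ and $0<\lambda\le1/2$ there are an integer
$l\le21\log(1/\lambda)$ and efficiently computable permutations $\Gamma_w$ of
$\{0,1\}^n$, $w\in\{0,1\}^l$, such that for all real functions $f_1,f_2$
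$$
 \big|\E_{y,w}f_1(y)f_2(\Gamma_wy)-\E f_1\E f_2\big|
 \le\lambda\,(\E f_1^2)^{1/2}(\E f_2^2)^{1/2}.
$$
\end{lemma}
Here $w$ describes a walk of length $\lceil6\log(1/\lambda)\rceil$ in the
Margulis--Gabber--Galil graph on $({\mathbb Z}/2^{n/2}{\mathbb Z})^2$. This
graph is defined by 8 permutations, its nontrivial eigenvalues are at most
$5\sqrt2$ in absolute value, and $(5\sqrt2/8)^6<1/2$.

A random variable has {\em min-entropy} at least $t$ if it takes no value with
probability greater than $2^{-t}$. Two distributions are {\em $\xi$-close} if
they differ by at most $\xi$ on every event. A map $\Ext(u,a)$ is a
{\em $(t,\xi)$-extractor} if $\Ext(U,a)$ is $\xi$-close to uniform whenever
$U$ has min-entropy at least $t$ and the {\em seed} $a$ is uniform and
independent of $U$.

\begin{lemma}\cite[Theorem 1.5]{guv09}\label{lem:guv}
Fix $\alpha>0$. For all positive integers $t\le n$ and all $\xi>0$ there is an
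efficiently computable $(t,\xi)$-extractor with $n$ input bits,
$O(\log n+\log(1/\xi))$ seed bits and at least $(1-\alpha)t$ output bits.
\end{lemma}

\subsection{The bipartite graphs}
Our graphs have the left part $[N]=\{1,\dots,N\}$ and may have multiple edges.
For a right vertex $v$ let $E(v)$ be the set of its edges, and let $u(e)$ be
the left end of the edge $e$.

\begin{lemma}\label{lem:graph}
There is a constant $C_1$ with the following property. Let $0<\xi\le1/2$ and
let $\nu,b,k$ be positive integers with $k\ge\theta b$ and
$k\ge C_1\log(1/\xi)$. Put
$$
 N=2^\nu,\qquad D=2^k,\qquad M=2^{\max(0,\nu-b-k)},\qquad\Delta=ND/M.
$$
In time polynomial in $ND$ one can construct a graph with $N$ left vertices of
degree $D$ and $2M$ right vertices of degree at most $\Delta$ for which the
following holds. Let $\psi\ge0$ be a function on $[N]$ with sum $\mu>0$, and
suppose that $\psi(u)\le2^b\mu/N$ for all $u$. For a right vertex $v$ put
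$\psi(v)=D^{-1}\sum_{e\in E(v)}\psi(u(e))$, and call $v$ {\em overloaded} if
$\psi(v)>2\mu/M$. Then
$$
 \sum_{v\text{ \rm overloaded}}\psi(v)\le2\xi\mu .
$$
\end{lemma}
\begin{proof}
Let $\beta=b+k$, so that $\beta\le2k/\theta$. If $\nu\le\beta$, then $M=1$. In
this case we attach all the edges to one of the two right vertices, and no
vertex is overloaded. Assume now that $\nu>\beta$. We first construct a
$(\nu-b,\xi)$-extractor
$$
 \Ext:\{0,1\}^\nu\times\{0,1\}^k\to\{0,1\}^{\nu-\beta},
$$
by the method used for sources of high min-entropy in \cite{gw97,rvw00}.

Let $\xi_0=\xi/5$ and $k_0=\lceil\log(1/\xi_0)\rceil$. For large $C_1$ we have
$k_0\le k/2$. If $\nu\le13\beta$, put $n_0=\nu$. Otherwise choose
$n_0\in\{12\beta,12\beta+1\}$ so that $\nu-n_0$ is even. Apply Lemma
\ref{lem:guv} with $\alpha=\theta/52$. Since $\alpha n_0\le k/2$, after
discarding output bits we obtain an $(n_0-b-k_0,\xi_0)$-extractor $\Ext_0$
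with $n_0$ input bits and $n_0-\beta$ output bits. Its seed length is at most
$C(\log k+\log(1/\xi))$, which is at most $k/2$ for large $C_1$. If $n_0=\nu$
we take $\Ext=\Ext_0$, ignoring the unused seed bits.

Otherwise write $u=(y,z)$, where $z$ has $n_0$ bits. Suppose that $(Y,Z)$ has
min-entropy at least $\nu-b$. The values $y$ of probability less than
$2^{-k_0-(\nu-n_0)}$ have total probability at most $\xi_0$. Given any other
value of $Y$, the variable $Z$ has min-entropy at least $n_0-b-k_0$. Hence
\begin{equation}\label{eq:block}
 (Y,\Ext_0(Z,a))\text{ is $2\xi_0$-close to }(Y,W),
\end{equation}
where $W$ is uniform and independent of $Y$. Take the permutations $\Gamma_w$
of $\{0,1\}^{\nu-n_0}$ given by Lemma \ref{lem:gg} for $\lambda=2^{-b/2-k_0}$.
Then $l\le11\beta\le n_0-\beta$. Define
$$
 \Ext\big((y,z),(a_1,a_2)\big)=\big(y',\Ext_0(z,a_2)\big),\qquad y'=\Gamma_wy,
$$
where $w$ consists of the first $l$ bits of $\Ext_0(z,a_1)$.

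The density $f$ of $Y$ with respect to the uniform distribution is at most
$2^b$, so $\E f^2\le2^b$. By Lemma \ref{lem:gg}, if $w$ were uniform and
independent of $Y$, then $\Gamma_wY$ would be $\xi_0$-close to uniform. By
(\ref{eq:block}), $Y'$ is therefore $3\xi_0$-close to uniform. For each $a_1$
the map $(y,z)\mapsto(y',z)$ is a bijection, so $(Y',Z)$ also has min-entropy
at least $\nu-b$. It is independent of $a_2$. Applying (\ref{eq:block}) to
$(Y',Z)$, we see that the output of $\Ext$ is $5\xi_0$-close to uniform.

Now join $u$ to $\Ext(u,a)$ for each of the $D$ seeds $a$. This graph has $M$
right vertices, and $P(v)=\psi(v)/\mu$ is the output distribution of $\Ext$ on
the source $\psi/\mu$. The set $T$ of overloaded vertices satisfies
$|T|/M\le P(T)/2$ and $P(T)\le|T|/M+\xi$, whence $P(T)\le2\xi$. Finally, split
each right vertex $v$ into $\lceil\deg(v)/\Delta\rceil$ vertices of degree at
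most $\Delta$. This gives at most $2M$ vertices, and we add isolated ones to
get exactly $2M$. An overloaded vertex of the new graph is a part of an
overloaded vertex of the old one, so the estimate is preserved.
\end{proof}

\subsection{The local codes}
A right vertex will multiply the symbols on its edges by weights and signs and
add them up. The signs are taken from the dual of the double-error-correcting
BCH code. Similar matrices serve as local ingredients in \cite{ind07,glr10}.
Their operator norm is too large for our purpose, and the next lemma gets
around this by distinguishing symbols according to their size.

\begin{lemma}\label{lem:signs}
Let $\Delta\ge2$ be a power of $2$ and let
$Q=2^{\lceil(1-\omega)\log\Delta\rceil}$. There are explicit functions
$\chi_1,\dots,\chi_\Delta:\F_Q\to\{\pm1\}$ such that for all $w\in\R^\Delta$
$$
 \Big(\E_z\Big|\sum_e w_e\chi_e(z)\Big|^2\Big)^{1/2}\le3\|w\|_q .
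$$
\end{lemma}
\begin{proof}
Since $1/(1-\omega)=1+(2-q)/(2q)$, we have
$1\le\Delta/Q\le Q^{(2-q)/(2q)}\le Q$. Take the functions
$(-1)^{\Tr(\alpha z+\beta z^3)}$, where $\alpha$ runs over $\F_Q$ and $\beta$
over a set of $\Delta/Q$ elements of $\F_Q$. The functions with a given
$\beta$ are orthonormal. By the Carlitz--Uchiyama bound \cite{cu57},
$|\sum_z(-1)^{\Tr f(z)}|\le2\sqrt Q$ for every cubic polynomial $f$. Therefore
$|\E\chi_e\chi_{e'}|\le2/\sqrt Q$ for $e\ne e'$.

Write $w=w'+w''$, where $w'$ consists of the $\lfloor\sqrt Q\rfloor$ entries
of largest absolute value. The bound on the correlations gives
$$
 \E\Big|\sum w'_e\chi_e\Big|^2\le\|w'\|_2^2+\frac2{\sqrt Q}\|w'\|_1^2
 \le3\|w'\|_2^2\le3\|w\|_q^2 .
$$
The entries of $w''$ are at most $Q^{-1/(2q)}\|w\|_q$ in absolute value.
Applying the Cauchy--Schwarz inequality to the $\Delta/Q$ orthonormal systems,
we get
$$
 \E\Big|\sum w''_e\chi_e\Big|^2\le\frac\Delta Q\|w''\|_2^2
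 \le\frac\Delta Q\|w''\|_\infty^{2-q}\|w\|_q^q\le\|w\|_q^2 .
$$
It remains to note that $\sqrt3+1<3$.
\end{proof}

The weights will be determined by labels, which are obtained by polynomial
hashing.

\begin{lemma}\label{lem:labels}
Let $R$ be a power of $2$ with $R^d\ge\Delta$, and let $P_1,\dots,P_\Delta$ be
distinct polynomials of degree less than $d$ over $\F_R$. For a uniform
$(\alpha,\beta,\gamma)\in\F_R^3$ put $L_e=\alpha P_e(\gamma)+\beta$. Then each
$L_e$ is uniform, and for $e\ne e'$ and $J,J'\subset\F_R$
$$
 \Pr[L_e\in J,\ L_{e'}\in J']\le d\,\Pr[L_e\in J]\Pr[L_{e'}\in J'].
$$
\end{lemma}
\begin{proof}
The label $L_e$ is uniform for all fixed $\alpha,\gamma$. Given $\gamma$ with
$P_e(\gamma)\ne P_{e'}(\gamma)$, the pair $(L_e,L_{e'})$ is uniform. The other
values of $\gamma$ have probability at most $(d-1)/R$. Hence the pair takes
each value with probability at most $1/R^2+(d-1)/R^2$.
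\end{proof}

\section{Random ensemble of embeddings}\label{sect:random}
We recall where random embeddings come from \cite{lwz81,pis83}. For each
coordinate $u$ take an independent Poisson process of unit intensity on
$(0,\infty)$. Let each point $\tau$ of this process contribute
$\pm x_u\tau^{-1/p}$, with a random sign. The sum $Z(x)$ of all the
contributions is a $p$-stable variable:
\begin{equation}\label{eq:stable}
 -\ln\E\cos Z(x)=\sum_u\int_0^\infty\big(1-\cos(x_u\tau^{-1/p})\big)\,d\tau
 =c_p\|x\|_p^p ,
\end{equation}
where $c_p=\int_0^\infty(1-\cos\tau^{-1/p})\,d\tau$ is finite and positive.
Hence $\E|Z(x)|^r$ is proportional to $\|x\|_p^r$, and the rows of a random
embedding are independent samples of a suitably modified form $Z$.

Of this discussion we shall use only the second equality in
(\ref{eq:stable}), which is a change of variable. The two lemmas of this
section show that the weight $\tau^{-1/p}$ may be truncated and rounded, and
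that it is enough to reproduce $\E\cos Z(x)$ approximately.

\begin{lemma}\label{lem:weights}
Let $0<\xi\le1/2$ and $0<\tau_0<1/\xi\le\tau_*$. Let $g$ be a step function
which vanishes outside $(\tau_0,\tau_*]$ and satisfies
\begin{equation}\label{eq:g}
 (1-\xi)\tau^{-1/p}\le g(\tau)\le\tau^{-1/p}\qquad(\tau_0<\tau\le\tau_*).
\end{equation}
Then for all $x\in\R^N$ and $\zeta>0$
\begin{align}
 \sum_u\int\one\{|x_ug(\tau)|>\zeta\}\,d\tau&\le\zeta^{-p}\|x\|_p^p,
 \label{eq:large}\\
 \sum_u\int|x_ug(\tau)|^q\,\one\{|x_ug(\tau)|\le\zeta\}\,d\tau
 &\le C\zeta^{q-p}\|x\|_p^p. \label{eq:small}
\end{align}
The function $\Psi(x)=\sum_u\int(1-\cos(x_ug(\tau)))\,d\tau$ satisfies
\begin{equation}\label{eq:Psi}
 \Psi(x)-c_p\|x\|_p^p\le C\xi^c(1+\|x\|_p)^2 .
\end{equation}
If $|\supp x|\le\xi/\tau_0$, then the left-hand side of {\rm(\ref{eq:Psi})}
may be replaced by its absolute value.
\end{lemma}
\begin{proof}
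If $|x_ug(\tau)|>\zeta$, then $\tau<\zeta^{-p}|x_u|^p$. This gives
(\ref{eq:large}). The $u$th term of (\ref{eq:small}) is at most
$$
 \int_0^\infty\min(\zeta,|x_u|\tau^{-1/p})^q\,d\tau
 =\frac q{q-p}\,\zeta^{q-p}|x_u|^p .
$$
Let us compare $\Psi$ with the sum in (\ref{eq:stable}). If $y'$ lies between
$(1-\xi)y$ and $y$, then $|\cos y-\cos y'|\le\min(2,\xi y^2)$. So replacing
$g(\tau)$ by $\tau^{-1/p}$ on $(\tau_0,\tau_*]$ changes $\Psi(x)$ by at most
$$
 \sum_u\int_0^\infty\min(2,\xi x_u^2\tau^{-2/p})\,d\tau=C\xi^{p/2}\|x\|_p^p .
$$
The two omitted ranges of $\tau$ contribute nonnegative amounts to
(\ref{eq:stable}), which proves (\ref{eq:Psi}). The range $\tau>\tau_*$
contributes at most $C\|x\|_2^2\,\tau_*^{1-2/p}\le C\xi^{2/p-1}\|x\|_p^2$. The
range $\tau\le\tau_0$ contributes at most $2\tau_0|\supp x|$. The last claim
follows.
\end{proof}

Since $0<r<2$, there is a constant $c'_r>0$ such that
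\begin{equation}\label{eq:moment}
 |y|^r=c'_r\int_0^\infty(1-\cos ty)\,t^{-1-r}dt\qquad(y\in\R).
\end{equation}
Put $c_{p,r}=c'_r\int_0^\infty(1-e^{-c_pt^p})t^{-1-r}dt$. This number is
positive, and it is finite because $r<p$.

\begin{lemma}\label{lem:moment}
Let $X$ be a real random variable and let $0<\rho\le1$. Suppose that for all
$t>0$ we have $1-\E\cos tX\le Ct^p$ and
\begin{equation}\label{eq:hyp}
 e^{-c_pt^p}-\E\cos tX\le\rho(1+t)^4 .
\end{equation}
Then $\E|X|^r-c_{p,r}\le C\rho^c$. If {\rm(\ref{eq:hyp})} holds for the
absolute value of its left-hand side, then
$\big|\E|X|^r-c_{p,r}\big|\le C\rho^c$.
\end{lemma}
\begin{proof}
By (\ref{eq:moment}),
$$
 \E|X|^r-c_{p,r}=c'_r\int_0^\infty\big(e^{-c_pt^p}-\E\cos tX\big)t^{-1-r}dt .
$$
Let $T=\rho^{-1/12}$. The difference in parentheses is at most $\min(2,Ct^p)$
in absolute value. So the ranges $t<1/T$ and $t>T$ contribute at most
$C(T^{r-p}+T^{-r})$ in absolute value. On the remaining range we use
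(\ref{eq:hyp}) and the estimate
$\int_{1/T}^T\rho(1+t)^4t^{-1-r}dt\le C\rho T^6=C\rho^{1/2}$.
\end{proof}

\section{Explicit embeddings and their distortion}\label{sect:explicit}
We now build a matrix with at most $\eta N$ rows that imitates the form $Z$ on
all sparse vectors of $\R^N$.

Here is the idea. Fix $x$ with $\|x\|_p=1$ and a small threshold $\zeta$. By
(\ref{eq:large}), on average only a bounded number of the contributions exceed
$\zeta$. These large contributions determine the distribution of the sum, and
they must occur almost independently. The others are numerous, but they only
have to cancel. By (\ref{eq:small}), a bound in terms of their $\ell_q$ norm
is enough for that, and Lemma \ref{lem:signs} supplies it.

We cut the range of $\tau$ into intervals, and represent each interval by $H$
copies of a code on a graph, each copy having intensity $1/H$. One copy seldom
contains two large contributions, so its distribution is determined by first
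moments. The copies are then made almost independent at a small cost in the
number of rows.

Let us fix the parameters. Let $0<\eta\le1$, let $\xi\le1/2$ be a power of
$1/2$, and put
\begin{equation}\label{eq:param}
 H=2/\xi,\qquad h=\log H,\qquad
 b_0=\lceil C_2(h^2+\log(1/\eta))\rceil,\qquad\delta=\xi2^{-b_0}.
\end{equation}
Let $N=2^\nu\ge1/\delta$. For $j\ge0$ define
$$
 k_j=\lceil\theta b_j\rceil,\qquad b_{j+1}=b_j+k_j,\qquad
 \tau_j=2^{b_j}/N,\qquad I_j=(\tau_j,\tau_{j+1}].
$$
Let $s$ be the first index with $\tau_s\ge1/\xi$. Since $\tau_0\le\xi$, we
have $s\ge1$. The $b_j$ are distinct integers with $b_j\ge(1+\theta)^jb_0$.
Therefore we can choose $C_2$ so large that $\omega b_0/4\ge\log(2/\eta)$,
$\sum_j2^{-k_j}\le\xi$, and for all $j$
\begin{equation}\label{eq:C2}
 \max\Big(h,\ C_1h,\ \log\frac2{p\xi}\Big)\le k_j\le2\theta b_j,
 \qquad 23(j+2h)^2\le\frac{\omega b_j}4 .
\end{equation}

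For $j<s$, divide $I_j$ into $2^{2k_j}-2^{k_j}$ {\em cells} of length
$\kappa_j=2^{-k_j}\tau_j$. On the cell with right end $\tau$ let $g$ be a
rational constant between $(1-\xi/2)\tau^{-1/p}$ and $\tau^{-1/p}$. Let $g=0$
outside $(\tau_0,\tau_s]$. Since $(1+2^{-k_j})^{-1/p}\ge1-\xi/2$, condition
(\ref{eq:g}) holds with $\tau_*=\tau_s$. Note also that $\xi/\tau_0=\delta N$.

\subsection{Basic construction}\label{sect:basic}
Fix $j<s$ and write $b,k,\kappa$ for $b_j,k_j,\kappa_j$. Apply Lemma
\ref{lem:graph} with $b+2k$ and $2k$ in place of $b$ and $k$. Its hypotheses
hold because $2k\ge\theta(b+2k)$ and $k\ge C_1h$. We obtain a graph with
$$
 D=2^{2k},\qquad M\tau_j=\max(\tau_j,2^{-4k}),\qquad
 \Delta=\frac{2^{b+2k}}{M\tau_j}.
$$
Put
\begin{equation}\label{eq:R}
 R=\frac{HD}{2M\kappa}=\frac{2^{3k}H}{2M\tau_j}.
\end{equation}
We have $2^{-4k}\le M\tau_j\le H/2$ and $H\le2^k$. Hence $R$ and $\Delta$ are
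powers of 2 with
$$
 2^{3k}\le R\le2^{8k-1},\qquad2^b\le\Delta\le2^{b+6k}\le R^d .
$$
Number the edges at every right vertex, and give them the signs $\chi_e$ of
Lemma \ref{lem:signs} and the labels $L_e$ of Lemma \ref{lem:labels}. Assign
distinct elements of $\F_R$ to the cells of $I_j$. For $L\in\F_R$ let $g[L]$
be the value of $g$ on the cell assigned to $L$, and let $g[L]=0$ if there is
no such cell.

We define a matrix $B_j$ with $N$ columns. Its rows are indexed by a right
vertex $v$, a triple $(\alpha,\beta,\gamma)\in\F_R^3$ and an element
$z\in\F_Q$, and
$$
 B_j(x)=\sum_{e\in E(v)}\chi_e(z)\,w_e,\qquad w_e=g[L_e]\,x_{u(e)} .
$$
In coding terms, every left vertex repeats its symbol on all its edges, and
every right vertex encodes the symbols it receives with the local code. The
number of rows is a power of 2, say $2^{n_j}$, and
\begin{equation}\label{eq:rows}
 2^{n_j}=2MR^3Q\le2^{24k}M\Delta^{1-\omega}\le2^{26k-\omega b}N
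 \le2^{-\omega b_j/2}N .
\end{equation}

A given edge belongs to $E(v)$ with probability $1/(2M)$, and its label is
then uniform. By (\ref{eq:R}) we have $D/(2MR)=\kappa/H$. So for every
function $f$ with $f(0)=0$,
\begin{equation}\label{eq:intensity}
 \E\sum_{e\in E(v)}f(w_e)=\frac1H\sum_u\int_{I_j}f(x_ug(\tau))\,d\tau .
\end{equation}

Fix $x$ and $\zeta>0$. Call the symbol $w_e$ {\em large} if $|w_e|>\zeta$ and
{\em small} otherwise. Accordingly write $B_j(x)=B'_j+B''_j$, where $B'_j$ is
the sum of the terms with large symbols. Put
\begin{gather*}
 \psi_j(u)=\int_{I_j}\one\{|x_ug(\tau)|>\zeta\}\,d\tau,\qquad
 \mu_j=\sum_u\psi_j(u),\\
 \Psi'_j=\sum_u\int_{I_j}\big(1-\cos(x_ug(\tau))\big)
         \one\{|x_ug(\tau)|>\zeta\}\,d\tau .
\end{gather*}
Let $K$ be the number of large symbols at $v$. By (\ref{eq:intensity}),
$\E K=\mu_j/H$.

\begin{lemma}\label{lem:one}
We have
\begin{equation}\label{eq:one-small}
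 \E|B''_j|^q\le\frac9H\sum_u\int_{I_j}|x_ug(\tau)|^q\,
 \one\{|x_ug(\tau)|\le\zeta\}\,d\tau .
\end{equation}
The number $a_j=1-\E\cos B'_j$ satisfies $0\le a_j\le2\mu_j/H$ and
\begin{equation}\label{eq:one-large}
 |Ha_j-\Psi'_j|\le2^{1-k_j}+4\xi\mu_j+8d\mu_j^2/H .
\end{equation}
\end{lemma}
\begin{proof}
The symbols $w_e$ do not depend on $z$. Since $q\le2$, Lemma \ref{lem:signs}
gives
$$
 \E_z|B''_j|^q\le(\E_z|B''_j|^2)^{q/2}\le9\sum_{w_e\text{ small}}|w_e|^q ,
$$
and (\ref{eq:one-small}) follows from (\ref{eq:intensity}).

Clearly $0\le a_j\le2\Pr[K\ge1]\le2\mu_j/H$. Let us compare $1-\cos B'_j$ with
the sum of $1-\cos w_e$ over the large symbols, whose expectation is
$\Psi'_j/H$. The two quantities are equal if $K\le1$, and both lie in $[0,2K]$
otherwise. Therefore
\begin{equation}\label{eq:coll}
 |Ha_j-\Psi'_j|\le2H\,\E\big[K\one\{K\ge2\}\big].
\end{equation}
If $\mu_j<2^{-k}$, the right-hand side is at most $2\mu_j\le2^{1-k}$ and we
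are done.

Let $\mu_j\ge2^{-k}$. Then $\psi_j(u)\le\tau_{j+1}\le2^{b+2k}\mu_j/N$ for all
$u$, so Lemma \ref{lem:graph} applies to $\psi_j$. Given $v$, the symbol on an
edge $e\in E(v)$ is large with probability $\psi_j(u(e))/(\kappa R)$. By
(\ref{eq:R}) and Lemma \ref{lem:labels},
$$
 \E[K\mid v]=\frac{2M}H\psi_j(v),\qquad
 \E[K(K-1)\mid v]\le d\,\big(\E[K\mid v]\big)^2 .
$$
For overloaded $v$ we bound $K\one\{K\ge2\}$ by $K$. These vertices contribute
at most $2\xi\mu_j/H$ to the expectation in (\ref{eq:coll}). For the other
vertices we bound it by $K(K-1)$ and use $\E[K\mid v]\le4\mu_j/H$. They
contribute at most $(4d\mu_j/H)\E K=4d\mu_j^2/H^2$. This proves
(\ref{eq:one-large}).
\end{proof}

\subsection{Combined construction}\label{sect:combined}
We wish to add up $H$ copies of each of the forms $B_0,\dots,B_{s-1}$.
Independent copies would need far too many rows. We reuse the row index in the
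manner of the generator of Impagliazzo, Nisan and Wigderson \cite{inw94}, and
pay for this with the factor $2^{-\omega b_j/2}$ gained in (\ref{eq:rows}).

\begin{lemma}\label{lem:merge}
There are a set $\Omega$ with $|\Omega|\le\eta N/2$ and efficiently computable
maps
$$
 \pi_{j,i}:\Omega\to\{0,1\}^{n_j},\qquad\sigma_{j,i}:\Omega\to\{\pm1\}
 \qquad(0\le j<s,\ 1\le i\le H)
$$
with the following properties. Each $\pi_{j,i}$ is uniformly distributed. For
any functions $X_j:\{0,1\}^{n_j}\to\R$, the sum
$X=\sum_{j,i}\sigma_{j,i}X_j(\pi_{j,i})$ satisfies
$$
 \E|X|^q\le H\sum_j\E|X_j|^q,\qquad
 \Big|\E\cos X-\prod_j(\E\cos X_j)^H\Big|\le\xi .
$$
\end{lemma}
\begin{proof}
We first merge two functions $U$ and $V$, defined on strings of $n'\ge1$ and
$n''\ge1$ bits. Let $n$ be the least even integer with $n\ge\max(n',n'')$, and
regard both as functions on $\{0,1\}^n$ that ignore the extra bits. With
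$\Gamma_w$ as in Lemma \ref{lem:gg}, put
$$
 W(y,w,\sigma)=U(y)+\sigma V(\Gamma_wy),\qquad\sigma=\pm1 .
$$
The function $W$ is defined on strings of at most
$\max(n',n'')+23\log(1/\lambda)$ bits, and both $y$ and $\Gamma_wy$ are
uniform. For real numbers $t,t'$ we have
$$
 \E_\sigma|t+\sigma t'|^q\le(t^2+t'^2)^{q/2}\le|t|^q+|t'|^q,\qquad
 \E_\sigma\cos(t+\sigma t')=\cos t\cos t' .
$$
Together with Lemma \ref{lem:gg} this gives
\begin{equation}\label{eq:merge}
 \E|W|^q\le\E|U|^q+\E|V|^q,\qquad|\E\cos W-\E\cos U\E\cos V|\le\lambda .
\end{equation}

For each $j$, merge $H$ copies of $X_j$ along a complete binary tree of depth
$h$, and call the result $U_j$. Put $V_{s-1}=U_{s-1}$, and for $j=s-2,\dots,0$
obtain $V_j$ by merging $U_j$ with $V_{j+1}$. Let $X=V_0$ and let $\Omega$ be
its domain. In the merges that form $U_j$, and in the one that forms $V_j$, we
use $\lambda=2^{-j}H^{-2}$. Then $X$ has the required form, with maps
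$\pi_{j,i},\sigma_{j,i}$ that do not depend on the functions $X_j$.

The first inequality of the lemma follows from (\ref{eq:merge}) by induction.
In the second one the errors add up, because all the factors are at most 1 in
absolute value. There are at most $H$ merges for each $j$, so the total error
is at most $\sum_j2^{-j}/H\le\xi$.

A copy of $X_j$ passes through at most $h+j+1\le j+2h$ merges, and in each of
them $\log(1/\lambda)\le j+2h$. By (\ref{eq:rows}) and (\ref{eq:C2}),
$$
 \log|\Omega|\le\max_j\big(n_j+23(j+2h)^2\big)\le\nu-\omega b_0/4
 \le\nu-\log(2/\eta). \qedhere
$$
\end{proof}

Our matrix $Y$ has rows indexed by $\Omega$ and is given by
$$
 Y(x)=\sum_{j=0}^{s-1}\sum_{i=1}^H\sigma_{j,i}\,(B_jx)_{\pi_{j,i}} .
$$

\begin{lemma}\label{lem:main}
For every $x\in\R^N$,
\begin{align}
 1-\E\cos Y(x)&\le C\|x\|_p^p, \label{eq:tail}\\
 \big|\E\cos Y(x)-e^{-\Psi(x)}\big|&\le C\xi^c(1+\|x\|_p)^4. \label{eq:main}
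\end{align}
\end{lemma}
\begin{proof}
Let $P=\|x\|_p^p$. For a threshold $\zeta$ write $Y(x)=Y'+Y''$, where $Y'$ and
$Y''$ are the sums formed as in Lemma \ref{lem:merge} from the functions
$B'_j$ and $B''_j$, respectively. From Lemma \ref{lem:merge},
(\ref{eq:one-small}), (\ref{eq:small}) and (\ref{eq:large}) we get
\begin{equation}\label{eq:two}
 \E|Y''|^q\le C\zeta^{q-p}P,\qquad\sum_j\mu_j\le\Lambda:=\zeta^{-p}P .
\end{equation}

First take $\zeta=1$. Since each $\pi_{j,i}$ is uniform, the probability that
some copy contains a large symbol is at most $\sum_j\mu_j\le P$. If no copy
does, then $Y(x)=Y''$. By (\ref{eq:cos}),
$1-\E\cos Y(x)\le2P+\E|Y''|^q\le CP$. This is (\ref{eq:tail}).

Now take $\zeta=\xi^{1/(4p)}$, so that $\Lambda=\xi^{-1/4}P$. We pass from
$\E\cos Y(x)$ to $e^{-\Psi(x)}$ in five steps. By (\ref{eq:two}),
$$
 |\E\cos Y(x)-\E\cos Y'|\le\E|Y''|\le C(\zeta^{q-p}P)^{1/q}.
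$$
By Lemma \ref{lem:merge},
$$
 \Big|\E\cos Y'-\prod_j(1-a_j)^H\Big|\le\xi .
$$
Since $|1-a_j|\le1$ and $|1-a_j-e^{-a_j}|\le a_j^2/2$,
$$
 \Big|\prod_j(1-a_j)^H-e^{-H\sum_ja_j}\Big|\le\frac H2\sum_ja_j^2
 \le\frac{2\Lambda^2}H=\xi\Lambda^2 .
$$
By (\ref{eq:one-large}) and the choice of $C_2$,
$$
 \Big|H\sum_ja_j-\sum_j\Psi'_j\Big|\le2\xi+4\xi\Lambda+4d\xi\Lambda^2 .
$$
Finally, by (\ref{eq:cos}) and (\ref{eq:small}),
$$
 0\le\Psi(x)-\sum_j\Psi'_j\le C\zeta^{q-p}P .
$$
The function $e^{-t}$ is 1-Lipschitz for $t\ge0$, and each of the five bounds
is at most $C\xi^c(1+P)^2$. Since $1+P\le2(1+\|x\|_p)^2$, this proves
(\ref{eq:main}).
\end{proof}

\subsection{The embeddings}
We can now estimate the distortion. The first result is a restricted isometry
property from $\ell_p$ to $\ell_r$, of the kind that Friedland and Gu\'edon
\cite{fg13} established for random matrices.

\begin{theorem}\label{th:sparse}
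Let $0<r<p<2$ and $\epsilon,\eta\in(0,1]$. There is a number
$\delta\ge\eta^C2^{-C\log^2(2/\epsilon)}$ with the following property. For
every $N\ge1/\delta$ one can compute, deterministically and in time polynomial
in $N$, a rational matrix $A$ with $N$ columns and at most $\eta N$ rows such
that
\begin{alignat*}{2}
 \|Ax\|_r&\le(1+\epsilon)\|x\|_p&&\qquad\text{for all }x\in\R^N,\\
 \|Ax\|_r&\ge(1-\epsilon)\|x\|_p&&\qquad\text{if }|\supp x|\le\delta N .
\end{alignat*}
\end{theorem}
\begin{proof}
Round $N$ up to a power of 2, construct $Y$, and keep its first $N$ columns.
The number of rows is $m=|\Omega|\le\eta N$. Let $\|x\|_p=1$. We apply Lemmas
\ref{lem:main} and \ref{lem:weights} to the vectors $tx$, $t>0$. They show
that $X=Y(x)$ satisfies the hypotheses of Lemma \ref{lem:moment} with
$\rho=C\xi^c$, provided that $\xi$ is small enough to make $\rho\le1$. If
$|\supp x|\le\delta N$, the hypothesis with the absolute value holds as well.

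Hence there is a power $\xi$ of $1/2$, with $\log(1/\xi)\le C\log(2/\epsilon)$,
for which the quantity
$$
 (mc_{p,r})^{-1/r}\|Yx\|_r=\big(\E|Y(x)|^r/c_{p,r}\big)^{1/r}
$$
is at most $1+\epsilon/4$ for all unit vectors $x$, and at least
$1-\epsilon/4$ for the sparse ones. Let $A$ be $Y$ multiplied by a rational
number within a factor $1\pm\epsilon/4$ of $(mc_{p,r})^{-1/r}$. The bound on
$\delta$ follows from (\ref{eq:param}).

It remains to check the running time. We have $H\le N$, and
$2^{b_j}\le2N/\xi\le N^2$ for $j<s$. So there are $O(\log N)$ graphs, and all
the graphs and finite fields used have size polynomial in $N$. The values of
$g$ can be written with $O(\log N)$ binary digits. An entry of $Y$ is a signed
sum of polynomially many such values, and the terms are found from the maps of
Lemmas \ref{lem:signs}, \ref{lem:labels} and \ref{lem:merge}.
\end{proof}

Our main result is the explicit form of the Johnson--Schechtman theorem.

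\begin{theorem}\label{th:js}
Let $0<r<p<2$. There is a constant $C=C(p,r)$ such that for all $n\ge1$ and
$0<\epsilon<1$ one can compute a rational $m\times n$ matrix $A$ with
$m\le2^{C\log^2(2/\epsilon)}n$ and
$$
 (1-\epsilon)\|x\|_p\le\|Ax\|_r\le(1+\epsilon)\|x\|_p\qquad(x\in\R^n).
$$
The algorithm is deterministic, and its running time is polynomial in
$2^{C\log^2(2/\epsilon)}n$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{th:sparse} with $\eta=1$ and $N=\lceil n/\delta\rceil$, and
keep the first $n$ columns.
\end{proof}

To bring the dimension close to $n$ we append a multiple of the identity
matrix, as is done in the random setting in \cite{fg13}.

\begin{theorem}\label{th:tight}
Let $0<r<p<2$. For all $n\ge1$ and $0<\eta\le1$ there is an explicit embedding
of $\ell_p^n$ into $\ell_r^m$ with $m\le(1+\eta)n$ and distortion at most
$(2/\eta)^C$, where $C=C(p,r)$.
\end{theorem}
\begin{proof}
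Take $\delta$ from Theorem \ref{th:sparse} with $\epsilon=1/2$, so that
$1/\delta\le(2/\eta)^C$. If $n<1/\delta$, the identity map has distortion
$n^{1/r-1/p}\le\delta^{-1/r}$. Otherwise let $A$ be the matrix of that theorem
for $N=n$, let $k=\lfloor\delta n\rfloor$, and put
$$
 Tx=(Ax,\ k^{1/p-1/r}x).
$$
(The scalar may be replaced by a rational number within a factor of 2.) By
H\"older's inequality,
$\|Tx\|_r\le C(n/k)^{1/r-1/p}\|x\|_p\le C\delta^{-1/r}\|x\|_p$.

For the lower bound write $x=x'+x''$, where $x'$ consists of the $k$ entries
of largest absolute value. Then $\|x''\|_\infty\le k^{-1/r}\|x\|_r$, and so
$\|x''\|_p\le k^{1/p-1/r}\|x\|_r\le\|Tx\|_r$. The triangle inequality holds in
$\ell_p$ and $\ell_r$ up to a constant factor. Therefore
$$
 \|x'\|_p\le2\|Ax'\|_r\le C(\|Ax\|_r+\|Ax''\|_r)
 \le C(\|Ax\|_r+\|x''\|_p)\le C\|Tx\|_r ,
$$
and $\|x\|_p\le C\|Tx\|_r$.
\end{proof}

\section{Families of embeddings and their construction complexity}
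\label{sect:complexity}
The table compares our embeddings of $\ell_p^n$ into $\ell_1^m$ with the
families mentioned in the introduction. The numbers $p,\epsilon,\eta,\gamma$
are fixed.

\medskip
\begin{center}\small
\begin{tabular}{lllll}
 & exponent & dimension $m$ & distortion & construction\\ \hline
\cite{js82,pis83} & $1<p<2$ & $O(n)$ & $1+\epsilon$ & random\\
Theorem \ref{th:js} & $1<p<2$ & $O(n)$ & $1+\epsilon$ & explicit\\
\cite{js03,fg11,fg13} & $1<p<2$ & $(1+\eta)n$ & $O(1)$ & random\\
Theorem \ref{th:tight} & $1<p<2$ & $(1+\eta)n$ & $O(1)$ & explicit\\
\cite{ind07} & $p=2$ & $n2^{O((\log\log n)^2)}$ & $1+\epsilon$ & explicit\\
\cite{glr10} & $p=2$ & $(1+\eta)n$ & $(\log n)^{O(\log\log\log n)}$ & explicit\\
\cite{is10} & $p=2$ & $O(n)$ & $1+\epsilon$ & $n^\gamma$ random bits
\end{tabular}
\end{center}
\medskip

For $p<2$ the explicit families thus match the random ones as functions of
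$n$. Since every embedding has $m\ge n$, the order of the dimension cannot be
improved. The dependence on $\epsilon$ in Theorem \ref{th:js} is
quasi-polynomial, and we do not claim that it is optimal. The square of the
logarithm enters only through the trees of depth $h$ in Lemma \ref{lem:merge}.

The matrix $Y$ does not depend on $r$. By Lemmas \ref{lem:weights} and
\ref{lem:main}, for every sparse unit vector $x$ a random coordinate of $Yx$,
taken with a random sign, has nearly the characteristic function of a
$p$-stable variable. The explicit matrix therefore reproduces the distribution
of $Z(x)$, and not only one of its moments.

The assumption $p<2$ is used in an essential way. The small symbols are
controlled by (\ref{eq:small}), which needs $q>p$, and the local code is
shorter than the degree only if $q<2$. As $p\to2$ the exponent $\omega$ tends
to 0 and our constants tend to infinity. The construction of an explicit
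embedding of $\ell_2^n$ into $\ell_1^{O(n)}$ with bounded distortion is not
settled by this paper.

\end{document}
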